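\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\def\C{\mathbb C}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\T{\mathcal T}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[One spectrum determines the core]{One spectrum determines the core of an asymptotically conic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators with potential growing like $x^{\alpha}$ on asymptotically conic manifolds of any dimension $d\geq 2$. Under explicit conditions on the end, the eigenvalues of a single operator are shown to determine the topology, the metric, and the potential of the compact part. For the harmonic oscillator, $\alpha=2$, this holds among all nontrapping manifolds with the given end. For rational $\alpha<2/(d-1)$ it holds among all manifolds with the given end, and obstacles are allowed. Admissible ends exist arbitrarily close to every model end, including the Euclidean one.
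\end{abstract}

\maketitle

\section{Introduction}

\noindent
In \cite{Krainer} Krainer carried Shubin's global calculus over to asymptotically conic manifolds, with the stated aim of developing the spectral theory of its fully elliptic operators. The basic examples are
$$
H=\Delta_g+V,\qquad g=dx^2+x^2g_Z,\quad V\sim x^{\alpha}\quad\text{for } x\gg1 .
$$
They have discrete spectrum, and for $\alpha=2$ the singularities of the Schr\"odinger trace were studied by Wunsch \cite{Wunsch}. The compact part of the manifold, which we call the core, is arbitrary. It is natural to ask how much of it the eigenvalues remember.

In one dimension, a single spectrum determines a potential that is known on half of the interval \cite{HL}, see also \cite{GS}. Some such knowledge is needed, since the harmonic oscillator on the line has infinitely many isospectral Schwartz perturbations \cite{MT}. In higher dimensions there are many isospectral pairs \cite{Sunada,GWW}. The positive results rest mostly on trace invariants, and they require analyticity and symmetry or a special background geometry \cite{GK,Zelditch}. For the harmonic oscillator, Guillemin, Uribe, and Wang \cite{GUW} recover generic analytic perturbations in two dimensions that are even in each variable, using the spectra for a whole family of semiclassical parameters. Arbitrary smooth manifolds have been recovered from operator-valued data, such as boundary spectral data \cite{BK,KOP} or the scattering matrix at all energies \cite{IL}.

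We prove that, for suitable ends, one list of eigenvalues suffices. The result applies to every core, without analyticity, symmetry, smallness, or genericity. The only restriction is a nontrapping assumption when $\alpha=2$. In particular, there are arbitrarily small perturbations of the harmonic oscillator on $\R^d$ whose spectrum determines any further smooth potential supported in the unit ball. The statements are Theorems~\ref{Harmonic} and \ref{Slow}. We know of no earlier theorem of this kind in dimension $d\ge2$.

The proof does not use trace invariants. Separation of variables on the end gives the quantization condition $\det(1+K(\lambda)G(\lambda))=0$. Here $K$ is an infinite symmetric matrix that describes the core, and $G$ is a known diagonal matrix. Such conditions are familiar in physics from \cite{BERW}. Isospectrality is therefore one scalar identity. The entries of $G$ have a Stokes phenomenon as $\lambda\to\infty$, and we show that the identity survives it. Repeating this step makes the entries of $G$ independent variables. We obtain all principal minors of $K$, and from these the Dirichlet-to-Neumann map of the core.

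Several ingredients are borrowed. The rotated solutions of Section~\ref{Model} are those of Sibuya \cite{Sibuya}, used with angular momentum in \cite{DT}. The principle that Stokes transformations preserve algebraic relations comes from the work of Ramis and \'Ecalle, see \cite{PS}. The recovery of a symmetric matrix from its principal minors is classical \cite{ES}, and the final step is the boundary control method \cite{BK,KOP}.

Throughout, the end is assumed known. We make no claim for $\alpha\ne2$ outside the stated range, for trapping cores when $\alpha=2$, or for the exactly rotation invariant end.

\section{Asymptotically conic manifolds and operators}\label{Setting}

\noindent
Let $(Z,g_Z)$ be a closed connected Riemannian manifold of dimension $d-1\geq1$. All Laplacians are nonnegative. An \emph{end} is the manifold $[1,\infty)\times Z$ with
\begin{equation}\label{End}
g=dx^2+x^2g_Z,\qquad V=x^{\alpha}+x^{-2}W(z)+\chi(x)f(z).
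\end{equation}
Here $\alpha>0$, the functions $W\geq0$ and $f$ are smooth and real, and $0\le\chi\in C_c^{\infty}((1,\infty))$. We assume that
$$
L=\Delta_{g_Z}+W+\tfrac14(d-2)^2
$$
is strictly positive. Its eigenvalues are $\nu_j^2$ with $0<\nu_0<\nu_1\le\cdots$, and $\varphi_j$ are real orthonormal eigenfunctions. By Weyl's law $\nu_j^{d-1}\asymp 1+j$. We put
$$
\beta=\alpha+2,\qquad \rho=\frac{\beta}{2\alpha}=\frac12+\frac1\alpha,\qquad \vartheta=\frac{\pi}{\rho},\qquad f_{jl}=\int_Z f\varphi_j\varphi_l .
$$

A \emph{filling} of the end is a connected smooth manifold $M=M_0\sqcup_Z([1,\infty)\times Z)$, with $M_0$ compact, together with a smooth metric $g$ and a smooth real potential $V$ that extend \eqref{End}. The manifold $M$ may have a boundary inside $M_0$, where we impose the Dirichlet condition. The operator $H=\Delta_g+V$ is selfadjoint with discrete spectrum, and spectra are always counted with multiplicity. If $\partial M=\emptyset$, then $H$ is fully elliptic in the weighted calculus of \cite{Krainer}, with radial function $x^{\beta/4}$ and anisotropy vector $(2,2,1)$.

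Two fillings are \emph{equivalent} if there is an isometry between them that matches the potentials and is the identity on the end. Symmetries of the end would produce inequivalent isospectral fillings, and the term $\chi f$ serves to break them. We require
\begin{itemize}
\item[(C)] $\chi\not\equiv0$, and $f_{0j}\neq0$ for all $j\geq1$.
\end{itemize}

\subsubsection*{Harmonic oscillator}

A filling is \emph{nontrapping} if it has no boundary and every geodesic leaves every compact set in both directions. The condition on the end is
\begin{itemize}
\item[(H)] The numbers $\cos(\pi\nu_j)$, $j\geq0$, are pairwise distinct.
\end{itemize}

\begin{theorem}\label{Harmonic}
Let $\alpha=2$, and assume \textup{(C)} and \textup{(H)}. If the spectra of two nontrapping fillings agree apart from finitely many eigenvalues, then the fillings are equivalent.
\end{theorem}

\subsubsection*{Slowly growing oscillators}

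For smaller $\alpha$ no dynamical assumption is needed. Let $J=\{j;\ \nu_j\notin\Q\}$. The condition on the end is now
\begin{itemize}
\item[(K)] $J$ contains all $j\geq1$, the numbers $1$ and $\nu_j$, $j\in J$, are linearly independent over $\Q$, and $\inf_{j\in J}(1+j)^3\dist(n\nu_j,\Z)>0$ for every $n\in\N$.
\end{itemize}

\begin{theorem}\label{Slow}
Let $\alpha$ be rational with $0<\alpha<2/(d-1)$, and assume \textup{(C)} and \textup{(K)}. Then any two isospectral fillings are equivalent. More generally, $M_1$ and $M_2$ are equivalent if the multiset $\spec H_2\setminus\spec H_1$ has $O(t^{\rho_0})$ elements below $t$, for some $\rho_0<\rho$.
\end{theorem}

\subsubsection*{Admissible ends}

Condition (C) holds for $f=\varphi_0^{-1}\sum c_j\varphi_j$ with any rapidly decreasing sequence of nonzero real numbers $c_j$. The spectrum of $\Delta_{g_Z}+W$ is simple for generic $W$. If $d\geq3$ it is also simple for $W=0$ and generic $g_Z$ \cite{Uhlenbeck}.

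\begin{proposition}
Suppose that $L$ has simple spectrum. For $t>0$ replace $W$ by $W+t$, or, if $W=0$ and $d\geq3$, replace $g_Z$ by $t^{-1}g_Z$. Then \textup{(H)} holds for all but countably many $t$, and \textup{(K)} holds for almost all $t$.
\end{proposition}
\begin{proof}
In the first case $\nu_j(t)^2=\nu_j^2+t$. In the second case $\nu_j(t)^2=t\mu_j+(d-2)^2/4$, where $\mu_j$ are the eigenvalues of $\Delta_{g_Z}$, and $\nu_0$ is a rational constant. The nonconstant functions $\nu_j(t)$ have distinct branch points, so together with $1$ they are linearly independent. Hence each nontrivial rational relation among them holds for at most countably many $t$.

In a compact interval of $t>0$, the set where $\dist(n\nu_j(t),\Z)<j^{-3}$ has measure $O(\nu_jj^{-3})=O(j^{-2})$. The Borel--Cantelli lemma completes the proof.
\end{proof}

For $Z=\mathbb S^{d-1}$ we may thus take $W$ and $f$ as small as we like. An isometry between connected Euclidean domains that fixes an open set is the identity, so the theorems have the following consequence.

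\begin{corollary}
Let $V_0\in C^{\infty}(\R^d)$ be real and given by \eqref{End} for $x=|y|\geq1$. Let $q$ range over the smooth real functions supported in the closed unit ball.
\begin{enumerate}[(a)]
\item Under the assumptions of Theorem~\ref{Harmonic} on the end, the spectrum of $\Delta+V_0+q$ determines $q$.
\item Under those of Theorem~\ref{Slow}, the Dirichlet spectrum of $\Delta+V_0+q$ on $\R^d\setminus\mathcal O$ determines $\mathcal O$ and $q|_{\R^d\setminus\mathcal O}$. Here $\mathcal O$ is any smooth compact obstacle in the open unit ball with connected complement.
\end{enumerate}
\end{corollary}

Both proofs use Carlson's theorem in the following form.

\begin{lemma}\label{Carlson}
Let $E$ be holomorphic in $\Im k>0$ and continuous up to the boundary, with $|E(k)|\le Ce^{a|k|}$. If $|E(k)|\leq Ce^{-bk}$ for $k>0$ with some $b>a$, then $E=0$.
\end{lemma}
\begin{proof}
The function $e^{(a+b)k/2}E(k)$ has exponential type in the half-plane and decays exponentially on the whole real line. It therefore vanishes \cite[\S5.8]{Titchmarsh}.
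\end{proof}

\section{The model problem on $\R_+\times Z$}\label{Model}

\noindent
Fix $R_0$ with $\supp\chi\subset(1,R_0)$, and let $R\geq4R_0$ and $S=\log R$. Write $s=\log x$ and $\kappa=(1+|\lambda|)^{1/2}$. For $x\ge R_0$, the function $x^{1-d/2}v(s)\varphi_j$ is annihilated by $H-\lambda$ if and only if
\begin{equation}\label{Radial}
v''=Qv,\qquad Q=\nu^2+e^{\beta s}-\lambda e^{2s},
\end{equation}
with $\nu=\nu_j$. We study this equation for all $s\in\C$. All constants are uniform in $\nu\geq\nu_0$, and a subscript $j$ indicates $\nu=\nu_j$.

\subsection{Green functions in the Stokes sectors}

Let $r(s,\lambda)$ be the solution with $r\sim e^{\nu s}$ as $\Re s\to-\infty$. It is $e^{\nu s}$ times an entire function of $e^{\beta s}$ and $\lambda e^{2s}$. The operator $h_\nu=e^{-2s}(-\partial_s^2+\nu^2+e^{\beta s})$ in $L^2(\R,e^{2s}ds)$ has discrete spectrum, with a uniform positive lower bound.

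For $\lambda\notin\spec h_\nu$ let $y(s,\lambda)$ be the solution that decays as $s\to+\infty$, normalized by $r'y-ry'=1$. By the Liouville--Green asymptotics \cite[Chapter~6]{Olver}, $y$ decays superexponentially along every horizontal line with $|\Im s|<\pi/\beta$. The resolvent of $h_\nu$ has kernel $r(s_<)y(s_>)$. We put $G=ry$ and
$$
G^{(m)}(s,\lambda)=G\bigl(s-2\pi im/\beta,\ e^{-im\vartheta}\lambda\bigr),\qquad m\in\N_0 .
$$
Since $e^{-i\vartheta}=e^{4\pi i/\beta}$, this substitution preserves \eqref{Radial} and multiplies $r$ by a constant. Hence $G^{(m)}=ry^{(m)}$, where $y^{(m)}$ decays along $\Im s=2\pi m/\beta$ and has Wronskian $1$ with $r$. In particular, as a function of $s$, the difference of any two $G^{(m)}$ is a multiple of $r^2$. The poles of $G^{(m)}$ lie on the ray $\arg\lambda=m\vartheta$.

\begin{lemma}\label{GreenBounds}
Fix $m$, and evaluate at $s=S$.
\begin{enumerate}[(a)]
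\item $|G^{(m)}|\leq C(1+\nu)^Ce^{C\kappa}/\dist(e^{-im\vartheta}\lambda,\spec h_\nu)$.
\item For large $|\lambda|$ on the ray $\arg\lambda=(m+\frac12)\vartheta$,
$$
|G^{(m+1)}-G^{(m)}|\leq C(1+\nu)^Ce^{-c|\lambda|^{\rho}} .
$$
\end{enumerate}
\end{lemma}
\begin{proof}
For a solution $v$ of \eqref{Radial} put $N_\mu(v)=\mu|v|+|v'|$. We use two facts.

First, let $\mu^2=\nu^2+\kappa^2$. On the line $\Re s=S$ we have $Q-\mu^2=O(\kappa^2)$, so the logarithmic derivative of $\mu^2|v|^2+|v'|^2$ along that line is $O(\kappa)$. Thus $N_\mu(v)$ changes by a factor of at most $Ce^{C\kappa}$ along a vertical segment of fixed length.

Second, suppose that $\mu\geq1$ and $|Q|\leq C\mu^2$ on $I_-=[s_0-1,s_0]$ and $I_+=[s_0,s_0+1]$. Interpolation gives
\begin{equation}\label{RankOne}
N_\mu(r)(s_0)\,N_\mu(y)(s_0)\leq C\mu^4\|r\|_{L^2(I_-)}\|y\|_{L^2(I_+)} .
\end{equation}
The product of the norms on the right is the norm, from $L^2(I_-)$ to $L^2(I_+)$, of the operator with kernel $r(s_<)y(s_>)$.

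For (a), apply \eqref{RankOne} at $s_0=S$ with spectral parameter $e^{-im\vartheta}\lambda$, use the resolvent bound for $h_\nu$, and move vertically.

For (b) it suffices to estimate $G^{(1)}-G^{(0)}=c(\lambda)r^2$ for $\arg\lambda=\vartheta/2$, at points with $\Re s=S$ and bounded imaginary part. Define $\sigma_*$ by $e^{\alpha\sigma_*}=|\lambda|/2$. Put $s_*=\sigma_*+i\pi/\beta$ and $\mu_*^2=\nu^2+|\lambda|^{2\rho}$. On the line $s=\sigma+i(\pi/\beta-\delta)$ we have
$$
Q=\nu^2+e^{i(\pi-\beta\delta)}e^{\beta\sigma}+e^{-2i\delta}|\lambda|e^{2\sigma}.
$$
Take $\delta=1/\mu_*$ and $\phi=\pi/2-(\beta+2)\delta/2$. After multiplication by $e^{-i\phi}$, each of the three terms has real part at least $\sin(\alpha\delta/2)$ times its modulus. Both $r$ and $y$ decay at the respective ends of this line. Integration by parts shows that the operator with kernel $r(s_<)y(s_>)$ on the line has norm at most $C/\delta$ on compactly supported functions. Apply \eqref{RankOne} with $\mu=\mu_*$ at $s_*-i\delta$, and move up by $\delta$, which costs a bounded factor. This gives $|G(s_*)|\leq C\mu_*^5$. Since $G^{(1)}(s_*)=\overline{G(s_*)}$, we obtain
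$$
|c(\lambda)|\,|r(s_*)|^2\leq C\mu_*^5 .
$$

On the line $\Im s=\pi/\beta$, the coefficient $Q$ is real, and $Q\geq\nu^2+|\lambda|e^{2\sigma}/2$ for $\sigma\leq\sigma_*$. Hence $p(\sigma)=|r(\sigma+i\pi/\beta)|$ solves $p''=Qp$ there and is increasing and convex. On $[\sigma_*-1,\sigma_*]$ we have $Q\geq c|\lambda|^{2\rho}$. It follows that
$$
p(\sigma_*)\geq\tfrac12e^{c|\lambda|^{\rho}}p(S+1),\qquad N_\mu(r)(S+i\pi/\beta)\leq C\mu\,p(S+1).
$$
Moving vertically costs $Ce^{C\kappa}$, which is absorbed because $\rho>1/2$.
\end{proof}

\begin{lemma}\label{Monodromy}
Let $n_0\in\N$ be such that $p=\beta n_0\in\N$, and put $b=e^{-4\pi in_0\nu}$. Then
$$
G^{(m+np)}=G^{(m)}+(1+b+\dots+b^{n-1})\bigl(G^{(m+p)}-G^{(m)}\bigr).
$$
At $s=S$, the meromorphic function $G^{(m+p)}-G^{(m)}$ of $\lambda$ is not identically zero if $b\neq1$. The function $G^{(1)}-G^{(0)}$ is never identically zero.
\end{lemma}
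\begin{proof}
Increasing $m$ by $p$ translates $s$ by $-2\pi in_0$ and fixes $\lambda$. This translation multiplies $r^2$ by $b$, and the formula follows.

At a pole of $G^{(m)}$ the residue is a nonzero multiple of $r^2$. The residue of $G^{(m+p)}$ is $b$ times as large, while $G^{(1)}$ is regular at the poles of $G^{(0)}$. So in both cases the difference is $c(\lambda)r^2$, where $c$ has a pole.
\end{proof}

\subsection{The harmonic oscillator}

Let $\alpha=2$. Put $a=(1+\nu)/2-\lambda/4$, $\zeta=e^{i\pi\lambda/2}$, and
$$
w^0(\lambda)=-\frac{\pi\,\Gamma(a)}{2\,\Gamma(1+\nu)^2\,\Gamma(a-\nu)},\qquad w^1(\lambda)=e^{-i\pi\nu}w^0(-\lambda).
$$
With the Chebyshev polynomials $U_{l-1}(\cos t)=\sin(lt)/\sin t$ we define
$$
\E(\theta)=\frac{e^{2i\theta\sin\pi\nu}-1}{\sin\pi\nu},\qquad
\Theta(\zeta)=\sum_{l\geq1}\frac{(-1)^{l-1}}{l}\,U_{l-1}(\cos\pi\nu)\,\zeta^l,\quad|\zeta|<1 .
$$
For integer $\nu$ we read $\E(\theta)=2i\theta$. Note that $|U_{l-1}|\leq l$ on $[-1,1]$.

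\begin{lemma}\label{Gamma}
We have
\begin{equation}\label{Jump}
G^{(0)}-G^{(1)}=r^2w^1\frac{2i\zeta}{1+\zeta e^{-i\pi\nu}},
\end{equation}
and for $\Im\lambda>0$ and $\theta\in\C$,
\begin{equation}\label{Group}
G^{(0)}+r^2w^0\E(\theta)=G^{(1)}+r^2w^1\E(\theta+\Theta(\zeta)).
\end{equation}
On compact real intervals $|r|+|r'|\leq C^{1+\nu}e^{C\kappa}$. For every $B>1$ we have $|w^0|\leq C_BB^{-\nu}e^{C_B\kappa}$ if $\dist(\lambda,[0,\infty))\geq1$.
\end{lemma}
\begin{proof}
By continuity we may assume $\nu\notin\Z$ in the identities. In terms of Kummer's function $M$, put
$$
r=x^{\nu}e^{-x^2/2}M(a,1+\nu,x^2),\qquad r_-=x^{-\nu}e^{-x^2/2}M(a-\nu,1-\nu,x^2).
$$
The connection formula for the decaying solution \cite[13.2.42]{DLMF} gives
$$
G^{(m)}=\frac{rr_-}{2\nu}+\frac{w^mr^2}{\sin\pi\nu},\qquad m=0,1 .
$$
The reflection formula for $\Gamma$ gives
$$
\frac{w^0}{w^1}=e^{i\pi\nu}\frac{\sin\pi(a-\nu)}{\sin\pi a}=\frac{1+\zeta e^{i\pi\nu}}{1+\zeta e^{-i\pi\nu}} .
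$$
For $|\zeta|<1$ this equals $\exp(2i\Theta(\zeta)\sin\pi\nu)$. Both identities follow.

The Volterra series for $r$ is majorized by $\Gamma(1+\nu)(2/\tau)^{\nu}I_\nu(\tau x)\leq x^{\nu}e^{\tau x}$ with $\tau=C\kappa$, and the equation then bounds $r'$.

For $w^0$, note that $\dist(a,(-\infty,0])\geq1/4$. Thus $|\Gamma(a)/\Gamma(a-t)|\leq C(1+|a|)$ for $0\le t<1$. Splitting off $\lfloor\nu\rfloor$ linear factors yields
$$
|w^0|\leq C(|\lambda|+2\nu+2)^{\nu+1}\,\Gamma(1+\nu)^{-2}.
$$
Now use $t^{\nu}/\Gamma(1+\nu)^2\leq e^{2\sqrt t}$ and Stirling's formula.
\end{proof}

\section{The boundary matrix on $M$}

\noindent
From now on $r$, $y^{(m)}$, and $G^{(m)}$ without further arguments denote the diagonal matrices with entries evaluated at $s=S$. A sequence $\gamma=(\gamma_j)$, also viewed as a diagonal matrix, is \emph{tempered} if $\|\gamma\|_N=\sup_j|\gamma_j|(1+\nu_j)^{-N}<\infty$ for some $N$. By Lemma~\ref{GreenBounds}, $G^{(m)}$ is tempered away from its ray of poles.

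\subsection{Definition and estimates}

Let $X=M\setminus\{x>R\}$ and $Z_R=\{x=R\}$. Let $H_X$ be the Dirichlet realization of $H$ on $X$, and $\Sigma=\spec H_X$. For a solution $u$ of $(H-\lambda)u=0$ on $X$ that vanishes on $\partial M$, write $v=x^{d/2-1}u$ on the end. The Dirichlet-to-Neumann map is $\Lambda(\lambda):v|_{Z_R}\mapsto\partial_sv|_{Z_R}$. We define
$$
K(\lambda)=\Lambda(\lambda)-\diag(r_j'/r_j),
$$
which is a symmetric matrix in the basis $(\varphi_j)$.

Let $\Sigma_c$ be the multiset of zeros of all the functions $r_j(S,\cdot)$. They are the Dirichlet eigenvalues of the operators $h_{\nu_j}$ on $(-\infty,S)$. By comparison with the Bessel operator, the $n$-th one is at least $c(\nu_j+n)^2$. Hence $\Sigma$ and $\Sigma_c$ both have counting function $O(t^{d/2})$. The poles of $K$ are simple, and the rank of a residue is at most the multiplicity of the pole in $\Sigma+\Sigma_c$.

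Let $\psi(x)$ be smooth, equal to $0$ for $x\leq R_0$ and to $1$ for $x\geq2R_0$. Put
$$
e_j=x^{1-d/2}r_j(\log x,\lambda)\varphi_j,\qquad F_j=(H-\lambda)\psi e_j=[\Delta_g,\psi]e_j .
$$
Suppose that $(H-\lambda)u_j=F_j$ on $X$ and $u_j|_{\partial M}=0$. Let $v$ be the boundary value belonging to the solution $\psi e_j-u_j$. With the bilinear pairing $(\cdot,\cdot)$ on $X$, Green's formula gives
\begin{equation}\label{GreenFormula}
r_l\,(Kv)_l=(F_j,\psi e_l)-(u_j,F_l).
\end{equation}
For $u_j=(H_X-\lambda)^{-1}F_j$ the left side is $r_jr_lK_{jl}$.

\begin{lemma}\label{KBound}
With $\delta=\dist(\lambda,\Sigma\cup\Sigma_c)$ we have
$$
|K_{jl}(\lambda)|\leq Ce^{C\kappa-c\nu_j-c\nu_l}(1+\delta^{-3}).
$$
\end{lemma}
\begin{proof}
By \eqref{GreenFormula} it suffices to bound the $H^1$ norm of $r_j(\cdot,\lambda)/r_j(S,\lambda)$ over $R_0\leq x\leq2R_0$ by $Ce^{C\kappa-c\nu_j}(1+\delta^{-1})$.

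If $\nu_j\geq C_1\kappa$ with $C_1$ large, then $\Re Q\geq\nu_j^2/2$ for $s\leq S$. Hence $(|r_j|^2)''\geq\nu_j^2|r_j|^2$, and so $|r_j(s)/r_j(S)|\leq e^{-\nu_j(S-s)/2}$. The equation controls the derivative.

If $\nu_j\leq C_1\kappa$, we solve the Dirichlet problem on $(-\infty,S)$ by the resolvent of $h_{\nu_j}$. This gives the bound $C\kappa^C(1+\delta^{-1})$, which suffices.
\end{proof}

We shall repeatedly use the following estimate. Suppose that $B\ge2$ and $|A_{jl}|\leq Be^{-c\nu_j-c\nu_l}$. Let $Y$ be an operator of norm at most $B$, or a diagonal matrix with $\|Y\|_N\leq B$. Then the singular values of $AY$ are at most $CB^2e^{-c'\nu_n}$, and Weyl's law gives
\begin{equation}\label{DetBound}
\log|\det(1+AY)|\leq C(\log B)^d .
\end{equation}
In particular
$$
\D(\lambda;\gamma)=\det(1+K(\lambda)\gamma)
$$
is defined for tempered $\gamma$. It is affine in each $\gamma_j$. It is continuous under coordinatewise convergence of sequences that are bounded in some norm $\|\cdot\|_N$. The order of its pole at a point is at most the multiplicity of that point in $\Sigma+\Sigma_c$.

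\subsection{Comparison of two fillings}

Objects belonging to the fillings $M_1$ and $M_2$ carry the corresponding index. Put
$$
D(\lambda)=\D_1(\lambda;G^{(0)}(\lambda))\big/\D_2(\lambda;G^{(0)}(\lambda)).
$$

\begin{lemma}\label{Divisor}
The function $D$ is meromorphic on $\C$, with divisor
$$
\spec H_1-\spec H_2-\Sigma_1+\Sigma_2 .
$$
If $\delta$ is the distance from $\lambda$ to $\Sigma_1\cup\Sigma_2\cup\Sigma_c\cup\spec H_2$, then
$$
\log|D(\lambda)|\leq C(\kappa+\log^+\delta^{-1})^d .
$$
\end{lemma}
\begin{proof}
For one filling let $\mathcal N=\Lambda-\diag(y_j'/y_j)$ be the sum of the interior and exterior Dirichlet-to-Neumann maps. It is a finitely meromorphic Fredholm family $H^{1/2}(Z)\to H^{-1/2}(Z)$. The Wronskian relation gives $\mathcal NG^{(0)}=1+KG^{(0)}$. Hence
$$
D=\det(\mathcal N_1\mathcal N_2^{-1})=\det\bigl(1+(K_1-K_2)\mathcal N_2^{-1}\bigr).
$$
Up to a constant factor, $\mathcal N^{-1}$ is the restriction of the kernel of $(H-\lambda)^{-1}$ to $Z_R\times Z_R$. Its norm on $L^2(Z)$ is therefore at most $C(1+\kappa^2/\dist(\lambda,\spec H))$. The estimate now follows from Lemma~\ref{KBound} and \eqref{DetBound}.

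Let $H_D$ be $H$ with an additional Dirichlet condition on $Z_R$, and let $\mathcal P(\lambda)$ be its two-sided Poisson operator. Green's formula gives Krein's identities
$$
\mathcal N'(\lambda)=-\mathcal P(\bar\lambda)^*\mathcal P(\lambda),\qquad
(H-\lambda)^{-1}-(H_D-\lambda)^{-1}=\mathcal P(\lambda)\mathcal N(\lambda)^{-1}\mathcal P(\bar\lambda)^* .
$$
Integrate around a point $\lambda_0$ and use cyclicity of the trace, as in \cite{BGHN}. The index $\frac1{2\pi i}\Tr\oint\mathcal N^{-1}\mathcal N'\,d\lambda$ is then the multiplicity of $\lambda_0$ for $H$ minus that for $H_D$. This index is additive under products, and for trace class perturbations of the identity it is the order of the determinant \cite{GohbergSigal}. The exterior parts of $H_D$ are the same for both fillings and cancel.
\end{proof}

\subsection{From principal minors to the manifold}

We use the following case of \cite[Theorem~1.1]{KOP}. Consider two smooth compact connected Riemannian manifolds with boundary, carrying smooth real potentials. Suppose that their Dirichlet-to-Neumann maps for the wave equation agree for all times on a common nonempty open part of the boundary, the Dirichlet data being zero elsewhere. Then there is an isometry between them that matches the potentials and is the identity on that part.

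\begin{proposition}\label{Minors}
Assume \textup{(C)}. If $K_1(\lambda)$ and $K_2(\lambda)$ have the same finite principal minors for all $\lambda$ in a nonempty open set, then $M_1$ and $M_2$ are equivalent.
\end{proposition}
\begin{proof}
The minors agree as meromorphic functions. Those of size one and two give $K_{1,jj}=K_{2,jj}$ and $K_{1,jl}=\pm K_{2,jl}$, with signs independent of $\lambda$.

To find the signs let $\lambda=-\tau^2$ with $\tau\to\infty$, and put $I(\tau)=\int\chi(x)e^{-2\tau(R-x)}dx$. Formula \eqref{GreenFormula} remains valid for a cutoff $\psi$ that vanishes near $x=1$ and equals $1$ for $x\geq x_1$, where $1<x_1<\inf\supp\chi$. In that case $F_j=\chi fe_j+[\Delta_g,\psi]e_j$. For fixed $j$, uniformly on $[1,R]$,
$$
r_j(\log x)/r_j(S)=(R/x)^{1/2}e^{-\tau(R-x)}(1+o(1)),
$$
and differentiation costs a factor $O(\tau)$.

After division by $r_jr_l$, the commutator terms contribute $o(I(\tau))$ to \eqref{GreenFormula}. The resolvent term is $O(\tau^{-2}I(\tau))$, because $\chi^2\leq C\chi$. Thus for both fillings
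$$
K_{jl}(-\tau^2)=R\,I(\tau)\,(f_{jl}+o(1)).
$$
By (C) it follows that $K_{1,0j}=K_{2,0j}\not\equiv0$ for all $j\ge1$. The minor with indices $0,j,l$ now determines $K_{0j}K_{jl}K_{l0}$, and hence $K_{jl}$. Therefore $\Lambda_1=\Lambda_2$.

By the Laplace transform, the Dirichlet-to-Neumann maps of the wave equations on $X_1$ and $X_2$ agree on $Z_R$. The cited theorem gives an isometry $X_1\to X_2$ that matches the potentials and fixes $Z_R$. It preserves normal geodesics, so it is the identity on $1\leq x\leq R$. We extend it by the identity.
\end{proof}

\section{Slowly growing oscillators}

\noindent
In this section we prove Theorem~\ref{Slow}. The assumption on $\alpha$ says that $\rho>d/2$, and in particular $\vartheta<\pi$. Fix $\rho'$ and $\rho''$ with
$$
\max\{\rho_0,d/2\}<\rho'<\rho''<\rho .
$$

By Lemma~\ref{Divisor} the poles of $D$ lie in $(\spec H_2\setminus\spec H_1)+\Sigma_1$. Let $A_2$ be the canonical product over these poles, and let $A_1=DA_2$. Let $\Pi$ be the canonical product over $\Sigma_1+\Sigma_2+\Sigma_c$. For tempered $\gamma$ the function
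$$
\Phi(\lambda;\gamma)=\Pi(\lambda)\bigl[A_2(\lambda)\D_1(\lambda;\gamma)-A_1(\lambda)\D_2(\lambda;\gamma)\bigr]
$$
is entire in $\lambda$.

All spectra involved have polynomially bounded counting functions. Each interval $[n,n+1]$ with $n$ large thus contains a radius $t$ for which the circle $|\lambda|=t$ has distance at least $t^{-C}$ from them. Apply Lemmas~\ref{KBound} and \ref{Divisor} and \eqref{DetBound} on these circles. The maximum principle then gives, for all $\lambda$,
\begin{equation}\label{PhiBound}
|\Phi(\lambda;\gamma)|\leq C\exp\bigl(C|\lambda|^{\rho'}+C(\log^+\|\gamma\|_N)^d\bigr).
\end{equation}

\subsection{Crossing the Stokes rays}

\begin{lemma}\label{Stokes}
For every $m\geq0$, the function $E_m(\lambda)=\Phi(\lambda;G^{(m)}(\lambda))$ vanishes on the complement of the ray $\arg\lambda=m\vartheta$.
\end{lemma}
\begin{proof}
For $m=0$ this is the definition of $A_1$. Assume that $E_m=0$. On the ray $\arg\lambda=(m+\frac12)\vartheta$ consider the entire function
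$$
t\mapsto\Phi\bigl(\lambda;\ G^{(m)}+te^{c|\lambda|^{\rho}}(G^{(m+1)}-G^{(m)})\bigr),
$$
with $c$ from Lemma~\ref{GreenBounds}(b). It vanishes at $t=0$. By Lemma~\ref{GreenBounds} and \eqref{PhiBound} it is $O(e^{C|\lambda|^{\rho'}})$ for $|t|\leq1$. The Schwarz lemma gives
$$
|E_{m+1}(\lambda)|\leq C\exp\bigl(C|\lambda|^{\rho'}-c|\lambda|^{\rho}\bigr)
$$
on this ray.

The closed sector
$$
(m+\tfrac12)\vartheta-\pi/\rho''\leq\arg\lambda\leq(m+\tfrac12)\vartheta
$$
contains no poles of $G^{(m+1)}$. There $E_{m+1}=O(e^{C|\lambda|^{\rho'}})$, again by Lemma~\ref{GreenBounds}(a) and \eqref{PhiBound}. In the variable $\lambda^{\rho''}$ the sector is a half-plane. On it $E_{m+1}$ has exponential type zero and decays faster than any exponential along one boundary ray. By Lemma~\ref{Carlson} it vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{Slow}}

Choose $n_0\in\N$ with $p=\beta n_0\in\N$, and with $2n_0\nu_0\in\Z$ if $\nu_0$ is rational. Let $b_j=e^{-4\pi in_0\nu_j}$. For $m\in\{0,1\}$ put $\Delta^m=G^{(m+p)}-G^{(m)}$.

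Fix a nonreal $\lambda$ off the finitely many rays $\arg\lambda\in\vartheta\Z$, such that $G_0^{(1)}\neq G_0^{(0)}$ and $\Delta^m_j\neq0$ for all $j\in J$ and $m\in\{0,1\}$. By Lemma~\ref{Monodromy} this excludes only countably many further points. For $t$ in the torus $\{|t_j|=1,\ j\in J\}$ put
$$
\gamma_j(t)=G_j^{(m)}+\frac{1-t_j}{1-b_j}\,\Delta^m_j,\qquad j\in J,
$$
and put $\gamma_0(t)=G_0^{(m)}$ if $0\notin J$. By the Diophantine part of (K), these sequences are bounded in some norm $\|\cdot\|_N$. So $t\mapsto\Phi(\lambda;\gamma(t))$ is continuous in the product topology. By (K) and Kronecker's theorem, every tail of the sequence $t^{(n)}=(b_j^n)_{j\in J}$ is dense in the torus.

If $0\in J$, then $\gamma(t^{(n)})=G^{(m+np)}$ by Lemma~\ref{Monodromy}. Lemma~\ref{Stokes} and density give $\Phi(\lambda;\gamma(t))=0$ for all $t$.

If $0\notin J$, then $G^{(m+np)}$ differs from $\gamma(t^{(n)})$ by $n\Delta_0^m$ in the coordinate $0$. Since $\Phi$ is affine in that coordinate, Lemma~\ref{Stokes} gives
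$$
\Phi(\lambda;\gamma(t^{(n)}))+n\,\Phi_1(t^{(n)})=0
$$
with a continuous function $\Phi_1$ on the torus. Thus $\Phi_1(t^{(n)})\to0$. By density of the tails $\Phi_1=0$, and again $\Phi(\lambda;\gamma(t))=0$ for all $t$.

Each $\gamma_j(t)$ with $j\in J$ runs through a circle, and $\Phi$ is affine in each coordinate. Hence $\Phi(\lambda;\gamma)=0$ whenever $\gamma$ differs from $G^{(m)}$ in finitely many coordinates $j\in J$. By continuity we may change all these coordinates in any tempered way. If $0\notin J$, the two choices $m=0,1$ supply two distinct values of $\gamma_0$, so this coordinate is free as well.

We have shown that $\Phi(\lambda;\gamma)=0$ for every tempered $\gamma$, for a dense set of $\lambda$ and hence for all $\lambda$. The choice $\gamma=0$ gives $A_1=A_2$. Therefore $\det(1+K_1\gamma)=\det(1+K_2\gamma)$ for all finitely supported $\gamma$. The coefficients of these polynomials in $\gamma$ are the principal minors, and Proposition~\ref{Minors} applies. \qed

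\section{The harmonic oscillator}

\noindent
We turn to Theorem~\ref{Harmonic}. Now $\rho=1\leq d/2$, so the determinants grow too fast for the argument of Lemma~\ref{Stokes}. Instead we differentiate with respect to the exponentially small quantity $\zeta$ in Lemma~\ref{Gamma}. Write
$$
\lambda=k^2,\qquad k=\xi+i\eta,\qquad \zeta(k)=e^{i\pi k^2/2},\qquad |\zeta(k)|=e^{-\pi\xi\eta}.
$$
The radius $R$ may be anywhere in $[4R_0,8R_0]$.

\subsection{The outgoing resolvent}

Let $\omega(\sigma)$ be smooth with $0\leq\omega'\leq1/4$. We require that it vanishes exactly for $\sigma\leq\log(12R_0)$ and equals $\pi/3$ for large $\sigma$. Let $H^\omega$ be the operator on $M$ obtained from $H$ by the complex scaling $s=\sigma+i\omega(\sigma)$. The solution of \eqref{Radial} that decays along this contour is $y^{(1)}$.

\begin{lemma}\label{Nontrapping}
Let $M$ be nontrapping. For every $N$ there is $\xi_N$ such that $H^{\omega}-k^2$ has an inverse of norm at most $1$ on $L^2(M)$ for $\xi>\xi_N$ and $|\eta|<N$.
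\end{lemma}
\begin{proof}
Where $\omega=\pi/3$ we have $H^\omega=e^{-2\pi i/3}(\Delta_g+x^{-2}W)+e^{2\pi i/3}x^2$. For $u$ supported there,
\begin{equation}\label{Coercive}
-\Re\langle(H^\omega-\lambda)u,u\rangle\geq\tfrac12\|\nabla u\|^2+\tfrac12\|xu\|^2+\Re\lambda\,\|u\|^2 .
\end{equation}
Where $\omega>0$, the argument of the principal symbol of $H^\omega$ lies between $-2\omega-2\arctan\omega'$ and $-2\omega$, hence in $(-\pi,0)$. After multiplication by a suitable unimodular function of $x$, the operator therefore satisfies a G{\aa}rding inequality on the form domain of $H$. Thus $H^\omega-\lambda$ is Fredholm of index zero.

Put $h=1/\xi$ and $P=h^2(H^\omega-\lambda)$, and note that $h^2\lambda=1+O_N(h)$. The semiclassical principal symbol of $P$ has nonpositive imaginary part. It is elliptic where $\omega>0$, and elsewhere it is the geodesic Hamiltonian minus $1$. By nontrapping, every characteristic trajectory enters the elliptic region in both directions. The elliptic estimate and propagation of singularities \cite[Theorems~E.33 and E.47]{DZ} give
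$$
\|\chi_1u\|_{H^1_h}\leq Ch^{-1}\|Pu\|+O(h^{\infty})\|u\|
$$
for each compactly supported cutoff $\chi_1$. Applying \eqref{Coercive} to $u$ cut off to the far region, we obtain $\|u\|\leq C_Nh^{-1}\|Pu\|$ for small $h$. The inverse of $H^\omega-\lambda$ thus has norm at most $C_Nh$.
\end{proof}

Let $\Omega=\bigcup_N\{\xi>\xi_N,\ |\eta|<N\}$. We take the increasing sequence $\xi_N$ so large that Lemma~\ref{Nontrapping} holds for both fillings, that $\kappa\leq2\xi$ on $\Omega$, and that the two spectra agree on the image of $\Omega$. We are free to increase the $\xi_N$ further.

Let $\mathcal R^0=(H-\lambda)^{-1}$ and $\mathcal R^1=(H^\omega-\lambda)^{-1}$. Take $u_j=\mathcal R^mF_j$ in \eqref{GreenFormula}, with $\lambda\notin\Sigma\cup\Sigma_c$. Near $Z_R$ the modes of $x^{d/2-1}u_j$ are multiples of the $y_l^{(m)}$. By the Wronskian relation this means
$$
(1+G^{(m)}K)v=r_j\varphi_j .
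$$
So $1+G^{(m)}K$ has dense range and is invertible, and $\D(\lambda;G^{(m)})\ne0$. Moreover, the right side of \eqref{GreenFormula} is the $(l,j)$ entry of $r(1+KG^{(m)})^{-1}Kr$.

For a large constant $B$ put
$$
\T^m_{lj}=B^{-\nu_j-\nu_l}\bigl[(F_j,\psi e_l)-(\mathcal R^mF_j,F_l)\bigr],\qquad \hat w^m_j=B^{2\nu_j}w_j^m .
$$
These quantities do not depend on $R$. For every bounded sequence $\epsilon$ we have
\begin{equation}\label{Relative}
\frac{\D(\lambda;G^{(m)}+r^2w^m\epsilon)}{\D(\lambda;G^{(m)})}=\det(1+\T^m\hat w^m\epsilon).
\end{equation}
Lemma~\ref{Gamma} shows that
\begin{equation}\label{TBound}
|\T^m_{jl}|\leq Ce^{C\kappa-\nu_j-\nu_l}(1+\|\mathcal R^m\|).
\end{equation}

Choose $\eta_0$ such that $k^2$ has distance at least $1$ from $[0,\infty)$ and from both spectra when $\eta\geq\eta_0$. Below, $m=0$ refers to the half-plane $\eta\geq\eta_0$, and $m=1$ refers to $\Omega$. On these sets $\|\mathcal R^m\|\leq1$ and $|\hat w_j^m|\leq Ce^{C\kappa}$. For $\theta\in\ell^\infty$ let $\E(\theta)$ be the sequence with entries $\E_j(\theta_j)$, and define
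$$
\Psi^m(k;\theta)=\log\det\bigl(1+\T_1^m\hat w^m\E(\theta)\bigr)-\log\det\bigl(1+\T_2^m\hat w^m\E(\theta)\bigr).
$$
For a suitable $C_0$, this function is holomorphic and bounded by $1$ for $\|\theta\|_\infty<e^{-C_0\kappa}$. If $k\in\Omega$ and $\eta\geq\eta_1$, with $\eta_1$ large, then $\Theta(\zeta(k))$ lies well inside this ball. By \eqref{Group} and \eqref{Relative} we then have, for small $\theta$,
\begin{equation}\label{Shift}
\Psi^0(k;\theta)=\Psi^1\bigl(k;\theta+\Theta(\zeta(k))\bigr)-\Psi^1\bigl(k;\Theta(\zeta(k))\bigr).
\end{equation}

The next lemma is the only place where the equality of the spectra is used.

\begin{lemma}\label{Start}
After increasing the $\xi_N$, the function $\Psi^1(k;\Theta(\zeta(k)))$ extends from $\Omega\cap\{\eta\geq\eta_1\}$ to a holomorphic function $\Psi_*$ on $\Omega$ with $|\Psi_*|\leq e^{\xi}$.
\end{lemma}
\begin{proof}
Let $Y=\diag\bigl(2i\zeta\hat w_j^1/(1+\zeta e^{-i\pi\nu_j})\bigr)$ with $\zeta=\zeta(k)$. For nonreal $k\in\Omega$, formulas \eqref{Jump} and \eqref{Relative} give
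$$
q(k):=\frac{\det(1+\T_1^1Y)}{\det(1+\T_2^1Y)}=D(\lambda)\,\frac{\D_2(\lambda;G^{(1)})}{\D_1(\lambda;G^{(1)})} .
$$
This function is holomorphic and nonzero. For $\eta\geq\eta_1$ it equals $\exp\Psi^1(k;\Theta(\zeta(k)))$. The middle expression shows that it is independent of $R$.

Let $k_0\in\Omega$ be real. Dirichlet eigenvalues decrease strictly as $R$ grows, so we can choose $R$ with $k_0^2\notin\Sigma_1\cup\Sigma_2\cup\Sigma_c$. Then $D$ is regular and nonzero at $k_0^2$, by Lemma~\ref{Divisor} and the equality of the spectra. The other two determinants on the right are regular and nonzero there, as we saw above. Hence $q$ is holomorphic and has no zeros on the simply connected set $\Omega$. Let $\Psi_*$ be the appropriate branch of $\log q$.

For nonreal $k$ we have $\|Y\|\leq Ce^{C\kappa}(1+|\Im\lambda|^{-1})$ and $\T^0=(1+\T^1Y)^{-1}\T^1$. Therefore
$$
q=\det\bigl(1+(\T_1^1-\T_2^1)(Y-Y\T_2^0Y)\bigr).
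$$
From \eqref{TBound} and \eqref{DetBound} we get $\log|q|\leq C(\kappa+\log^+|\Im\lambda|^{-1})^d$. Exchanging the fillings gives the same bound for $-\log|q|$.

The function $\log|q|$ is harmonic, and the singularity of this bound is integrable. The mean value property therefore gives $\log|q|=O(\xi^d)$ in every horizontal half-strip. The gradient estimate for harmonic functions gives $\Psi_*=O(\xi^{d+1})$ there, and the claim follows.
\end{proof}

\subsection{Separating the exponential}

\begin{lemma}\label{Separation}
Let $E(k,\zeta)$ be holomorphic for $k\in\Omega$ and $|\zeta|<e^{-A\xi}$, with $|E|\leq Ce^{A\xi}$. Suppose that $E(k,\zeta(k))=0$ for $\eta\geq\eta_2$, where $\eta_2>A$. Then on every line $\eta=\mathrm{const}\geq\eta_2$,
$$
(\partial_\zeta E)(k,\zeta(k))=O(e^{-b\xi})\quad\text{as }\xi\to+\infty,\quad\text{for every }b .
$$
\end{lemma}
\begin{proof}
Write $E=\sum_lE_l(k)\zeta^l$, so that $|E_l|\leq Ce^{(l+1)A\xi}$. We claim that each $E_l$ is $O(e^{-b\xi})$ in every horizontal half-strip, for every $b$.

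Assume this for all smaller indices. Put $A'=(l+2)A$, and let $N\geq\eta_2$. On the line $\eta=N$, solve the equation $\sum E_{l'}\zeta(k)^{l'}=0$ for $E_l$. The terms with $l'<l$ decay faster than any exponential, and those with $l'>l$ give
$$
E_l=O(e^{(A'-\pi N)\xi}).
$$
On the line $\eta=-N$ we have $E_l=O(e^{A'\xi})$. Hence
$$
E_l(k)\exp\bigl(-A'k-i\pi(k+iN)^2/4\bigr)
$$
is bounded on both lines and grows at most exponentially between them. By the Phragm\'en--Lindel\"of theorem it is bounded in the half-strip. This says that $E_l=O(e^{A'\xi-\pi(\eta+N)\xi/2})$ for $|\eta|\le N$. Since $N$ is arbitrary, the claim follows.

Finally, consider the series $\sum lE_l\zeta(k)^{l-1}$. Each single term decays faster than any exponential. The sum of the terms with $l>l_0$ is $O(e^{2A\xi-l_0(\pi\eta-A)\xi})$, and $l_0$ is arbitrary.
\end{proof}

Let $\mathbf c=(\cos\pi\nu_j)_{j\geq0}$. For a polynomial $p$ we regard $p(\mathbf c)$ as a direction in $\ell^\infty$. The symbol $d^n$ denotes the $n$-th differential with respect to $\theta$.

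\begin{proposition}\label{Derivatives}
For all $n\geq1$ and all polynomials $p_1,\dots,p_n$,
$$
d^n\Psi^0(k;0)\,[p_1(\mathbf c),\dots,p_n(\mathbf c)]=0,\qquad\eta\geq\eta_0 .
$$
\end{proposition}
\begin{proof}
We pass from $n$ to $n+1$, starting at $n=0$. Put
$$
E(k,\zeta)=\begin{cases}\Psi^1(k;\Theta(\zeta))-\Psi_*(k),&n=0,\\[2pt]
d^n\Psi^1(k;\Theta(\zeta))\,[p_1(\mathbf c),\dots,p_n(\mathbf c)],&n\geq1.\end{cases}
$$
By Cauchy's estimates, $E$ satisfies the bounds of Lemma~\ref{Separation} for some $A$. We have $E(k,\zeta(k))=0$ for large $\eta$. For $n=0$ this is Lemma~\ref{Start}, and for $n\geq1$ it follows from \eqref{Shift} and the induction hypothesis.

Differentiating $\Theta$ and using \eqref{Shift} again, we find
$$
(\partial_\zeta E)(k,\zeta(k))=\sum_{l\geq1}(-\zeta(k))^{l-1}P_l(k),
$$
where
$$
P_l(k)=d^{n+1}\Psi^0(k;0)\,[U_{l-1}(\mathbf c),p_1(\mathbf c),\dots,p_n(\mathbf c)] .
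$$
The point is that $P_l$ is holomorphic in the \emph{whole} half-plane $\eta\geq\eta_0$. There $|P_l|\leq Cle^{A_1|k|}$, with $A_1$ independent of $l$.

Suppose that $P_1=\dots=P_{l-1}=0$. By Lemma~\ref{Separation}, on a line with $\eta$ large we have
$$
|P_l(k)|\leq C|\zeta(k)|^{1-l}e^{-b\xi}+C|\zeta(k)|e^{A_1|k|}
$$
as $\xi\to+\infty$, for every $b$. Hence $P_l=O(e^{-(\pi\eta-A_1)\xi})$. If $\pi\eta>2A_1$, then Lemma~\ref{Carlson}, applied above that line, gives $P_l=0$. So all $P_l$ vanish. The $U_{l-1}$ span the polynomials, and the induction is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{Harmonic}}

By (H) and the Weierstrass approximation theorem, each coordinate vector in $\ell^\infty$ is a bounded coordinatewise limit of vectors $p(\mathbf c)$. By \eqref{TBound}, the differentials of $\Psi^0$ are continuous under such limits in each argument. Proposition~\ref{Derivatives} therefore shows that all partial derivatives of $\Psi^0(k;\cdot)$ vanish at $0$. Thus $\Psi^0(k;\theta)=0$ for small, finitely supported $\theta$.

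Let $\eta>\eta_0$ and $\lambda\notin\R$. Then $r_j\neq0$ and $w_j^0\neq0$ for every $j$, and $\E_j'(0)=2i$. By \eqref{Relative},
$$
\D_1(\lambda;G^{(0)}+\gamma)=D(\lambda)\,\D_2(\lambda;G^{(0)}+\gamma)
$$
for small, finitely supported $\gamma$. Both sides are affine in each coordinate, so the identity holds for all finitely supported $\gamma$. By continuity it holds for all tempered $\gamma$.

The choice $\gamma=-G^{(0)}$ gives $D(\lambda)=1$. Hence $\D_1(\lambda;\gamma)=\D_2(\lambda;\gamma)$ for all tempered $\gamma$, so $K_1(\lambda)$ and $K_2(\lambda)$ have the same principal minors. Proposition~\ref{Minors} finishes the proof. \qed

\end{document}
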